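\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Morgan's angle conjecture for pairs of planes\\ with no dominant angle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Morgan conjectured a criterion for the union of two $m$-planes to be an
Almgren minimal set, and in 1994 Lawlor showed that it is necessary. We
prove the conjecture for all transverse pairs in which no characteristic
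angle exceeds a universal fraction of the sum of the angles, and for equal
angles when $m\ge6$. Such a pair is minimal if and only if its angles add
up to at least $2\pi/3$. For unoriented area we show that the threshold is
$\pi$. For two $2$-planes in $\R^4$ we prove minimality in an explicit part
of the conjectured range.
\end{abstract}

\section{Introduction}\label{intro}

In 1976 J.\ Taylor \cite{Ta} showed that a soap film in $\R^3$ is modelled,
near each of its points, on one of three minimal cones. David, De Pauw and
Toro \cite{DDT} later found a Reifenberg theorem that turns approximation
by such cones into a parameterization. David \cite{D1,D2} used it to extend
the theory to surfaces in $\R^n$, and there are now related results in
higher dimensions \cite{CES,LZ}. These theorems reduce the local study of
minimal sets to that of minimal cones. Outside $\R^3$ the list of cones is
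unknown; see \cite{HLZ} for recent examples.

The question is open even for the simplest candidate, the union of two
planes. We say that a closed set $E\subset\R^n$ with locally finite
$\HH^m$ measure is \emph{minimal} (in the sense of Almgren \cite{A}) if
\begin{equation}\label{min}
\HH^m(\psi(E\cap B))\ge \HH^m(E\cap B)
\end{equation}
for every ball $B$ and every Lipschitz map $\psi:\R^n\to\R^n$ that is the
identity outside $B$. The map may glue sheets together, and the glued part
is then counted once.

Let $P_1$ and $P_2$ be $m$-planes that meet only at the origin, and set
$X=P_1\cup P_2$. Projecting onto their span, we may assume that the ambient
space is $\R^{2m}=\C^m$. In suitable coordinates,
\begin{equation}\label{planes}
P_1=\R^m,\qquad
P_2=\{(e^{i\alpha_1}x_1,\dots,e^{i\alpha_m}x_m)\,;\,x\in\R^m\},
\end{equation}
where $0<\alpha_1\le\dots\le\alpha_m\le\pi/2$ are the characteristic angles.
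Set $\sigma=\alpha_1+\dots+\alpha_m$. Morgan conjectured (see \cite{M,La3})
that $X$ is minimal if and only if
\begin{equation}\label{conj}
\sigma\ge\frac{2\pi}{3}\quad\hbox{and}\quad
\alpha_m\le\frac{\pi}{3}+\alpha_1+\dots+\alpha_{m-1}.
\end{equation}
This is the soap film analogue of the angle theorem of Nance \cite{N} and
Lawlor \cite{La1} for oriented planes.

Lawlor \cite{La3} proved that $X$ is not minimal when (\ref{conj}) fails. In
the other direction, Liang \cite{Li1,Li2} proved that $X$ is minimal when all
the angles are close enough to $\pi/2$. Her proof is by compactness and gives
no explicit range. For $m\ge3$ the retractions of \cite{La2} also give a
sufficient condition, in terms of the smallest angle. To our knowledge no
transverse pair on the boundary of the region (\ref{conj}) was known to be
minimal. Here is our main result.

\begin{theorem}\label{main}
There is a constant $\e_0>0$, which does not depend on $m$, such that if
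\begin{equation}\label{spread}
\alpha_m\le\e_0\,\sigma,
\end{equation}
then $P_1\cup P_2$ is minimal if and only if $\sigma\ge2\pi/3$.
\end{theorem}

The second inequality in (\ref{conj}) follows from (\ref{spread}), so this is
Morgan's conjecture for these pairs. By Lawlor's theorem, what we have to
prove is the sufficiency.

\begin{remark}
No lower bound on $\alpha_1$ is needed, and the angles may have very
different sizes. The theorem implies the conjecture whenever
$\alpha_m\le2\e_0$, and shows that every pair with $\sigma\ge\pi/(2\e_0)$ is
minimal. On the critical set $\sigma=2\pi/3$, the proportion of $m$-tuples
for which (\ref{spread}) fails is at most $m(1-\e_0)^{m-1}$.
\end{remark}

\begin{remark}
We do not prove the whole conjecture. Condition (\ref{spread}) forces
$m\ge1/\e_0$, and we have not computed $\e_0$. Section \ref{other} contains
what we can prove in low dimensions.
\end{remark}

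\begin{remark}
Two constant special Lagrangian forms show that if $\sigma\ge2\pi/3$, one
cannot save area by gluing two embedded sheets with matching orientations. A
general deformation may also glue sheets with opposite orientations, or fold
a plane onto itself many times. Constant forms give no useful bound for
these competitors, and this is the main difficulty.
\end{remark}

We shall cut a competitor into an $(m-1)$-parameter family of
one-dimensional networks. Each network contains two simple arcs, whatever
the orientations and multiplicities are, and we estimate their weighted
length as in the Steiner problem. The method combines Lawlor's area
nonincreasing retractions and directed slicing \cite{La2,La4} with the paired
calibrations and curvy slicing of Lawlor and Morgan \cite{LM1,LM2}. The new
part is the construction of the slices. When $\sigma=2\pi/3$, Lawlor's
competitors of all sizes tie with the cone, so the slicing is not allowed to
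lose anything along them. We obtain it from a curve of planes that solves an
explicit differential equation, which makes the first order error vanish.

The paper is organized as follows. In Section \ref{other} we state the
companion results. Section \ref{slicing} contains the slicing criterion, and
in Section \ref{equal} we apply it to equal angles, where there is a closed
formula. Theorem \ref{main} is proved in Sections \ref{curve}--\ref{estimates}.
Section \ref{modtwo} deals with unoriented area, and Section \ref{four}, which
is independent of the others, with $\R^4$.

\section{Some other statements}\label{other}

For equal angles we get the sharp threshold from dimension $6$ on.

\begin{theorem}\label{Tequal}
Suppose that $m\ge6$ and $\alpha_1=\dots=\alpha_m=\alpha$. Then $X$ is minimal
if and only if $\alpha\ge2\pi/(3m)$.
\end{theorem}

At the threshold the cone belongs to a family of minimal sets. For
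$\Gamma\subset\C\setminus(-\infty,0)$, set
\[
\widehat\Gamma=\{u^{1/m}\omega\,;\,u\in\Gamma,\ \omega\in\Sp^{m-1}\subset\R^m\},
\]
where $u^{1/m}$ is the principal root.

\begin{corollary}\label{cor}
Let $m\ge6$ and $Y=[0,1]\cup(1+e^{i\pi/3}\R_+)\cup(1+e^{-i\pi/3}\R_+)$. Then
$\widehat Y$ is a minimal set in $\R^{2m}$.
\end{corollary}

The set $\widehat Y$ consists of a disk and two curved sheets that meet at
$120^\circ$ along a sphere. Its blow-down is a pair of planes, to which it is
not homeomorphic. Thus, even for minimal sets, closeness to this cone at a
single scale does not give a parameterization as in \cite{DDT}. For the
situation in $\R^3$, see \cite{CL}.

Next we consider unoriented area, that is, the mass of rectifiable chains
modulo $2$.

\begin{theorem}\label{Tmod}
Suppose that (\ref{spread}) holds, or that $m\ge6$ and the angles are equal.
Then $X$ is area minimizing modulo $2$ if and only if $\sigma\ge\pi$.
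\end{theorem}

When $m=2$, (\ref{conj}) asks that $\pi-\alpha_1-\alpha_2$ and
$\alpha_2-\alpha_1$ be at most $\pi/3$. We prove the sufficiency with $\pi/5$
in place of $\pi/3$. In particular this gives a short proof of the theorem of
\cite{Li1}.

\begin{theorem}\label{Tfour}
If $m=2$, $\pi-\alpha_1-\alpha_2\le\pi/5$ and $\alpha_2-\alpha_1\le\pi/5$, then
$X$ is minimal.
\end{theorem}

\section{A slicing criterion}\label{slicing}

Products and functions of vectors are taken coordinate by coordinate. For
instance, $P_2=e^{i\alpha}\R^m$ in (\ref{planes}). The scalar product is
$\ip{\cdot}{\cdot}$, and $|\cdot|$ is the Euclidean norm of a vector or a form.

Let $\Delta=\{b\in\R^m\,;\,b_j>0,\ \sum b_j=1\}$, and fix $b\in\Delta$. Each
$x\in\R^m\setminus\{0\}$ can be written in a unique way as $x=e^{tb}\omega$,
with $t\in\R$ and $\omega\in\Sp^{m-1}$. Set $V(x)=e^t$, $G_0(x)=\omega$ and
$V(0)=0$. Let $\mu$ be $\ip{b\omega}{\omega}$ times the volume form of
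$\Sp^{m-1}$. Then
\begin{equation}\label{polar}
dx_1\wedge\dots\wedge dx_m=dV\wedge G_0^*\mu .
\end{equation}

\begin{defn}\label{def}
A \emph{slicing} for $X$ consists of $b\in\Delta$, two continuous functions
$w_1,w_2:\C^m\to[0,\infty)$, and a map $G:U\to\Sp^{m-1}$, where
$w_3=w_1+w_2$ and $U=\{w_3>0\}$. We require that $w_1$, $w_2$ and $G$ be
locally Lipschitz on $U$, and that the following conditions hold.
\begin{itemize}
\item[(i)] For $i=1,2$ there is a linear isometry $I_i:P_i\to\R^m$ such that
$w_i=V\circ I_i$, $w_{3-i}=0$ and $G=G_0\circ I_i$ on $P_i\setminus\{0\}$.
\item[(ii)] The forms $\Phi_k=dw_k\wedge G^*\mu$, $k=1,2,3$, satisfy
$|\Phi_k|\le1$ almost everywhere on $U$.
\end{itemize}
\end{defn}

\begin{lemma}\label{crit}
If there is a slicing for $X$, then $X$ is minimal.
\end{lemma}

\begin{proof}
Set $\Psi=e^{(\log w_3)b}G$ on $U$ and $\Psi=0$ elsewhere. This is a continuous
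map to $\R^m$, and $\Psi=I_i$ on $P_i$. Let $\psi$ and $B$ be as in (\ref{min}).
Choose $R>1$ so that $w_3<R-1$ on $B\cup\psi(B)$, and set
$D_i=P_i\cap\{w_i\le R\}$. By (\ref{polar}), $\HH^m(D_i)=R\,\mu(\Sp^{m-1})$.
Since $X\cap B\subset D_1\cup D_2$, it is enough to prove that
\begin{equation}\label{goal}
\HH^m(\psi(D_1\cup D_2))\ge2R\,\mu(\Sp^{m-1}).
\end{equation}

Fix $\delta\in(0,1/2)$. Let $a\in\C^m$ be so small that
$|w_k(\psi+ta)-w_k(\psi)|<\delta$ on $D_1\cup D_2$ for $0\le t\le1$ and all $k$.
Set $\psi_a=\psi+a$ and $E=\psi_a(D_1\cup D_2)$. By Fubini's theorem we can
choose $a$ so that, at $\HH^m$-almost every point of $E\cap U$, the maps $w_k$
and $G$ are differentiable and $|\Phi_k|\le1$.

For $p\in\Sp^{m-1}$, set $E_p=\{z\in E\,;\,w_3(z)\ge\delta,\ G(z)=p\}$. By the
coarea formula \cite[3.2.22]{F}, almost every $E_p$ is rectifiable with finite
length, and
\begin{equation}\label{coarea}
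\int L(E_p)\,d\mu(p)\le\HH^m(E),\quad\hbox{where }
L(E_p)=\int_{E_p}\max_k|\partial_\tau w_k|\,d\HH^1
\end{equation}
and $\tau$ is the unit tangent to $E_p$.

We claim that for such a $p$ and $i=1,2$, the set $E_p$ contains a simple arc
$\gamma_i$ from a point where $w_i>R-3\delta$ to a point where $w_3=\delta$.
Let $J$ be the arc $\{e^{tb}p\,;\,\delta\le e^t\le R-\delta\}$, and let $K$ be its
preimage under $\Psi\circ\psi_a:D_i\to\R^m$. This map has degree $\pm1$ at the
points of $J$. Suppose that no component of $K$ meets the preimages of both
ends of $J$. Then $K$ is the disjoint union of two compact sets $K_0$ and $K_1$,
which contain the preimages of the lower and upper end respectively. The
degree of the restriction to a small neighborhood of $K_1$ is constant along
$J$. But it is $\pm1$ at the upper end and $0$ at the lower end, which is
impossible.

So some component of $K$ joins the two preimages. Its image under $\psi_a$ is a
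continuum of finite length in $E_p$, and hence is arcwise connected. If $x\in D_i$
is mapped to the upper end of $J$, then $w_3(\psi(x))>R-2\delta$. Therefore
$x\notin B$, $\psi(x)=x\in P_i$, and $w_i(\psi_a(x))>R-3\delta$. The claim follows.

If $\gamma_1$ and $\gamma_2$ are disjoint, we use $w_i$ on $\gamma_i$ and get
$L(E_p)\ge2R-8\delta$. Otherwise let $z$ be the first point of $\gamma_2$ that
lies on $\gamma_1$. Use $w_1$ on $\gamma_1$ before $z$, $w_2$ on $\gamma_2$ before
$z$, and $w_3$ on $\gamma_1$ after $z$. This gives
\[
L(E_p)\ge(R-3\delta-w_1(z))+(R-3\delta-w_2(z))+(w_3(z)-\delta)=2R-7\delta .
\]
Now (\ref{goal}) follows from (\ref{coarea}) by letting $\delta$ tend to $0$.
\end{proof}

The following notation will help us compute the $\Phi_k$. If $\Xi$ is an
$\R^m$-valued $1$-form and $a\in\R^m$, set
\[
[\Xi]=\Xi_1\wedge\dots\wedge\Xi_m,\qquad
[\Xi;a]=\sum_j(-1)^{j-1}a_j\,\Xi_1\wedge\dots\wedge\widehat{\Xi_j}\wedge\dots\wedge\Xi_m .
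\]
For a scalar $1$-form $\lambda$,
\begin{equation}\label{rankone}
[\Xi+a\lambda]=[\Xi]+\lambda\wedge[\Xi;a]\quad\hbox{and}\quad
[\Xi+a\lambda;a]=[\Xi;a].
\end{equation}
Contracting (\ref{polar}) with the vector field $bx$ gives
$V\,G_0^*\mu=[dx;bx]$. Hence, if $G=G_0\circ\rho$ and $w=h\,V\circ\rho$ for some
map $\rho$ and some function $h$, then
\begin{equation}\label{pull}
dw\wedge G^*\mu=h\,[d\rho]+dh\wedge[d\rho;b\rho].
\end{equation}

\section{The case of equal angles}\label{equal}

We prove the sufficiency in Theorem \ref{Tequal}. Rotate so that
$P_1=e^{i\alpha/2}\R^m$ and $P_2=e^{-i\alpha/2}\R^m$, and take $b_j=1/m$. Then
$V=|x|^m$, and $\mu$ is $1/m$ times the volume form of the sphere.

Set $q(z)=\sum z_j^2$. When $q\notin(-\infty,0]$, let $\zeta$ be its principal
square root. The vector $Z=z/\zeta$ satisfies $\sum Z_j^2=1$, so
\[
Z=(\cosh t)\,x+i(\sinh t)\,y
\]
with $t\ge0$ and $x,y\in\R^m$ orthonormal. Set $G(z)=x$. Set
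$w_1=|\zeta|^m\cos(m(\arg\zeta-\alpha/2))$ when
$|\arg\zeta-\alpha/2|<\pi/(2m)$, and $w_1=0$ at all other points. Define $w_2$ in
the same way with $-\alpha/2$. These functions are continuous, and (i) holds
because $m\alpha>\pi/2$.

At a point where $w_1$ and $w_2$ are both positive we have $m\alpha<\pi$ and
$w_3=2\cos(m\alpha/2)\Re\zeta^m$. Since $m\alpha\ge2\pi/3$, each $w_k$ has the form
$\Re(a\zeta^m)$, with $|a|\le1$, near almost every point of $U$. Since
$d\zeta=\sum Z_j\,dz_j$,
\[
|dw_k|\le m|\zeta|^{m-1}(\cosh2t)^{1/2}.
\]
Next let $n\in\R^m$ be a unit vector orthogonal to $x$. Then
\[
\ip{dG}{n}=\frac1{\cosh t}\Re\Big(\frac1\zeta\sum_j\Big(n_j-Z_j\sum_kn_kZ_k\Big)dz_j\Big).
\]
The norm of this form is $(|\zeta|\cosh t)^{-1}$ if $n\perp y$, and
$|\zeta|^{-1}(\cosh2t)^{1/2}$ if $n=y$. By Hadamard's inequality,
\[
|\Phi_k|\le\frac{\cosh2t}{\cosh^{m-2}t}\le1,
\]
because $\cosh2t=2\cosh^2t-1\le\cosh^4t$ and $m\ge6$. Theorem \ref{Tequal} now
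follows from Lemma \ref{crit}.

\begin{proof}[Proof of Corollary \ref{cor}]
For a finite union of segments $\Gamma$ we have
$\HH^m(\widehat\Gamma)=\omega_m\HH^1(\Gamma)$, where $\omega_m$ is the volume of the
unit ball of $\R^m$. The pair $X$ with $\alpha=2\pi/(3m)$ corresponds to the two
half lines $e^{\pm i\pi/3}\R_+$.

Suppose that a deformation in a ball $B$ decreases the measure of $\widehat Y$
by $\delta>0$. Fix $l$ large, and for $R\gg l$ let $Y_R$ consist of $[0,1]$ and the
two polygonal lines with vertices $1$, $1+le^{\pm i\pi/3}$, $Re^{\pm i\pi/3}$. Then
$\widehat Y_R=\widehat Y$ in $B$, and $\HH^1(Y_R)=2R+o(1)$ as $R\to\infty$.
Parameterizing each plane radially, we see that $\widehat Y_R$ is the image of
$X\cap\overline B(0,R^{1/m})$ under a Lipschitz map that is the identity outside
this ball. We compose the two deformations and save $\delta-o(1)$ on $X$. This
contradicts Theorem \ref{Tequal}.
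\end{proof}

\section{A curve of planes and its neighborhood}\label{curve}

We start the proof of Theorem \ref{main}, in the coordinates (\ref{planes}). We
assume (\ref{spread}) and, until the end of Section \ref{estimates}, that
$2\pi/3\le\sigma\le30$. The constants $C$ and those implicit in $O(\cdot)$ are
universal. In particular they do not depend on $m$.

We first join $P_1$ to the bisecting plane $e^{i\alpha/2}\R^m$ by planes
$e^{i\beta(\theta)}\R^m$, $0\le\theta\le\sigma/2$. Given $b\in\Delta$, set
$c(\theta)=b$ for $\theta\ge\pi/3$, and extend $c$ to $(0,\pi/3]$ by solving
\begin{equation}\label{ode}
c_j'=2\cot\theta\;c_j\,(c_j-|c|^2),\qquad1\le j\le m.
\end{equation}
Set $\beta(\theta)=\int_0^\theta c$. Equation (\ref{ode}) describes the planes that
contain the ellipsoidal cross-sections of a Lawlor neck \cite{La1,J}, but we
shall not need this fact.

\begin{lemma}\label{Lcurve}
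We can choose $b\in\Delta$ so that $\beta(\sigma/2)=\alpha/2$. With
$\e=\max_jb_j$, we then have $\e\le8\e_0$, $c(\theta)\in\Delta$, and
\begin{equation}\label{cbounds}
\min_kb_k\le c_j\le\e,\qquad|c_j'|\le\frac{2\e}{\theta}\,c_j,\qquad
\beta_j\le2\theta c_j .
\end{equation}
\end{lemma}

\begin{proof}
Equation (\ref{ode}) preserves the closed simplex $\overline\Delta$ and each of
its faces. So $b\mapsto2\beta(\sigma/2)/\sigma$ is a continuous map of
$\overline\Delta$ to itself that sends each face into itself. Such a map is onto.
A preimage of $\alpha/\sigma$ lies in $\Delta$, because all the $\alpha_j$ are
positive.

On the simplex, $\min_jc_j\le|c|^2\le\max_jc_j$. Hence, when $\theta$ decreases,
$\max_jc_j$ does not increase and $\min_jc_j$ does not decrease. This gives the
first two estimates in (\ref{cbounds}). Since $\e\le1$, the second one shows that
$c_j\ge b_j/4$ for $\theta\ge\pi/6$. Thus $\alpha_j/2\ge b_j\sigma/16$ and
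$\e\le8\e_0$. It also shows that $c_j(t)\le(\theta/t)^{2\e}c_j(\theta)$ for
$t\le\theta$, and the last estimate follows by integration.
\end{proof}

From now on $\e_0$, and hence $\e$, is as small as we need. For $z\in\C^m$ and
$\theta>0$, define
\begin{equation}\label{coords}
x+iy=e^{-i\beta(\theta)}z,\qquad\ell=|cx|,\qquad H=\ip{cx}{y},\qquad
\Lambda=\max(H,\,|y|-20\theta\ell).
\end{equation}
Notice that $\partial_\theta x=cy$ and $\partial_\theta y=-cx$. So $H=0$ says that
the distance $|y|$ from $z$ to the moving plane is critical. We would like to
define $\theta(z)$ by this equation. This is not possible near $P_1$, where $c'$
may be unbounded, and the second term in $\Lambda$ takes over there. Set
\[
W=\{z\,;\,H\le0\hbox{ at }\theta=\sigma/2\},\qquad
W_0=\{z\ne0\,;\,\Lambda\le0\hbox{ at }\theta=\sigma/2\}\subset W .
\]

\begin{lemma}\label{Ltheta}
The set $P_1\setminus\{0\}$ lies in the interior of $W_0$. For each
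$z\in W_0\setminus P_1$ there is a unique $\theta=\theta(z)\in(0,\sigma/2]$ such that
$\Lambda=0$. At this value $\ell>0$, and we set $r(z)=|y|/\ell\le20\theta$. If we
put $\theta=r=0$ on $P_1$, then $\theta$ and $r$ are locally Lipschitz on $W_0$.
\end{lemma}

\begin{proof}
Suppose that $z\ne0$ and $\Lambda=0$. Then $|y|\le20\theta\ell$, so $\ell>0$. By
(\ref{cbounds}), $|c'x|\le2\e\ell/\theta$ and $|cy|\le\e|y|$. Since $\theta\le15$,
\[
\partial_\theta H=-\ell^2+|cy|^2+\ip{c'x}{y}=-\ell^2(1+O(\e)),
\]
and $\partial_\theta(|y|-20\theta\ell)\le(-19+O(\e))\,\ell$. (We use one-sided
derivatives where needed.) So $\Lambda$ decreases at a definite rate through each
of its zeros. There is therefore at most one zero, and it is a locally Lipschitz
function of $z$. If $z\notin P_1$, then $\Lambda>0$ for small $\theta$, so the zero
exists when $z\in W_0$.

If $z\in P_1\setminus\{0\}$, then $x=(\cos\beta)z$ and $y=-(\sin\beta)z$, with
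$0<\beta_j\le\pi/4$. Hence $H<0$, and $|y|\le3\theta\ell$ by (\ref{cbounds}). So
$\Lambda<0$ for all $\theta\in(0,\sigma/2]$. This proves the first assertion, and
shows that $\theta$ and $r$ are continuous at $z$. They are Lipschitz near $z$
because $\ell\ge|x|\min_kb_k$, and because $|d\theta|+|dr|\le C/\ell$ off $P_1$ by the
formulas (\ref{dr})--(\ref{dB}) that we now derive.
\end{proof}

From here on the quantities in (\ref{coords}) are evaluated at $\theta(z)$. Define
$\R^m$-valued $1$-forms $\xi$ and $\eta$ by $\xi+i\eta=e^{-i\beta}dz$. Their $2m$
components are orthonormal, and
\begin{equation}\label{dx}
dx=\xi+cy\,d\theta,\qquad dy=\eta-cx\,d\theta .
\end{equation}
The functions $\theta$ and $r$ are invariant under dilations. So we shall always
compute at a point where $\ell=1$, and write
\[
e=cx,\qquad n=y/|y|.
\]
These are unit vectors, and $|y|=r$. We ignore the null sets where $y=0$ or
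$\theta=\pi/3$. By (\ref{dx}) and (\ref{cbounds}),
$d\ell=\ip{ce}{\xi}+O(\e/\theta)\,d\theta$, and so
\begin{equation}\label{dr}
dr=\ip{n}{\eta}-\ip{n}{e}\,d\theta-r\ip{ce}{\xi}+O(\e r/\theta)\,d\theta .
\end{equation}

We say that $z$ is of \emph{type A} if $H=0$, and of \emph{type B} otherwise. At
almost every point of type A we have $n\perp e$ and $dH=0$, which gives
\begin{equation}\label{dA}
d\theta=\frac{\ip{e}{\eta}+\ip{cy}{\xi}}{\kappa},\qquad
\kappa=1-|cy|^2-\ip{c'x}{y}.
\end{equation}
Near a point of type B we have $r=20\theta$, and (\ref{dr}) gives
\begin{equation}\label{dB}
d\theta=\frac{\ip{n}{\eta}-r\ip{ce}{\xi}}{20+\ip{n}{e}+O(\e)} .
\end{equation}

\section{Construction of the slicing}\label{construction}

Set $f(r)=\cos(r/4)$ for $r\le2\pi$ and $f(r)=0$ for $r\ge2\pi$. For $r\le2\pi$,
\begin{equation}\label{f}
1-f^2\ge r^2/40\quad\hbox{and}\quad f^2+f'^2\le1-r^2/50 .
\end{equation}
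Set $s=\max(\pi/3-\theta,0)$, and define
\[
g_1=\cos\Big(\frac\pi3-s\Big),\qquad
g_3=\max\Big(g_1,\ 1-\frac{s^2}4+\frac{rs}{100}\Big),\qquad g_2=g_3-g_1 .
\]
Let $F_k=fg_k$, which we see as a function of $(\theta,r)$. For $\theta\le\pi/3$ we
have $F_1=f\cos\theta$. For $\theta\ge\pi/3$ we have $F_3=f$ and $F_1=F_2=f/2$. Also,
\begin{equation}\label{g2}
g_2=0\ \hbox{ when }s\ge0.7\hbox{ and }r\le2\pi,
\end{equation}
because then $g_1>0.93>1-s^2/4+rs/100$. We write $N(F)=F^2+F_\theta^2+F_r^2$.

\begin{lemma}\label{Lmodel}
If $\theta<\pi/3$, $r<2\pi$ and $g_2>0$, then
\[
N(F_2)\le1-\frac{r+s}{200}\quad\hbox{and}\quad N(F_3)\le1-\frac{r^2+s^2}{100}.
\]
\end{lemma}

\begin{proof}
Here $s<0.7$. Let $g$ be $g_2$ or $g_3$. Since $0\le g\le1.01$ and
$f'^2=(1-f^2)/16$,
\begin{equation}\label{Nfg}
1-N(fg)\ge f^2(1-g^2-g_s^2-2g_r^2)+\tfrac67(1-f^2).
\end{equation}
For $g=g_3$, we expand and find that
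\[
g^2+g_s^2+2g_r^2\le1-\frac{s^2}5+\frac{rs}{100}+\frac{3r^2}{2\cdot10^4}
\le1-\frac{s^2}{10}+\frac{r^2}{2500}.
\]
The estimate for $F_3$ follows from (\ref{Nfg}) and (\ref{f}).

For $g=g_2$ we have $g_s=r/100-s/2-\sin(\pi/3-s)$. On $[0,0.7]$, the function
$s/2+\sin(\pi/3-s)$ decreases from $\sqrt3/2$ and stays above $2/3$. So
$-\sqrt3/2+r/100\le g_s\le-1/2$, and $0<g\le(1-s)/2$. Hence
$g^2+g_s^2+2g_r^2\le1-s/5-r/200$, and we conclude with (\ref{Nfg}).
\end{proof}

We now define the slicing, with $b$ as in Lemma \ref{Lcurve}. On $W_0$, set
\begin{equation}\label{M}
T=-\log\max(f,\tfrac12),\qquad M=Tc+\int_0^{\pi/3-s}c(t)\tan t\,dt,\qquad
S=\sum_jM_j=T-\log g_1,
\end{equation}
with $M=0$ on $P_1$, and then
\begin{equation}\label{Gw}
\rho=e^{-M}x,\qquad G=G_0(\rho),\qquad w_k=F_k\,e^{S}\,V(\rho).
\end{equation}
Set $w_k=0$ on $W\setminus W_0$. The $w_k$ are continuous on $W$. Indeed $M$ is
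bounded, so they tend to $0$ at the origin, and at the other points of the
boundary of $W_0$ in $W$ we have $r=10\sigma>2\pi$.

The reflection $z\mapsto z^*=e^{i\alpha}\overline z$ exchanges $P_1$ and $P_2$. At
$\theta=\sigma/2$ it sends $(x,y)$ to $(x,-y)$. So $W\cup W^*=\C^m$, and on
$W_0\cap W^*$ we have $\theta=\sigma/2$ and $w_1=w_2$. On that set $r$ and $\rho$ take
the same values at $z$ and $z^*$. We can therefore extend our maps to $W^*$ by
\[
G(z)=G(z^*),\qquad w_1(z)=w_2(z^*),\qquad w_2(z)=w_1(z^*).
\]
The resulting maps are locally Lipschitz on $U$, by Lemma \ref{Ltheta} and because
$T=O(r^2)=O(\theta^2)$ compensates for the growth of $c'$. On $P_1$ we have
$\rho(z)=z$, $F_1=1$ and $F_2=0$. So condition (i) of Definition \ref{def} holds.

Let us compute the $\Phi_k$ on $W_0$. By (\ref{M}), $dM=c\,dS+Tc'\,d\theta$. With
(\ref{dx}), and at a point where $\ell=1$, we get
\begin{equation}\label{Xi0}
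e^Md\rho=\xi+v\,d\theta-e\,dS,\quad\hbox{where }
v=cy-Tc'x=cy+O(\e r^2/\theta)=O(\e r).
\end{equation}
Then (\ref{pull}) and (\ref{rankone}) yield
\begin{equation}\label{Phi}
\Phi_k=F_k[\Xi]+dF_k\wedge[\Xi;bx],\quad\hbox{where }
\Xi=\xi+v\,d\theta+(b-c)x\,dS .
\end{equation}
The coefficients of $\Phi_k$ are invariant under dilations, so there is no loss
in taking $\ell=1$. Where $f>1/2$ we have $F_1e^S=1$, and the formula simplifies to
\begin{equation}\label{Phi1}
\Phi_1=[d\rho]=F_1\,[\xi+v\,d\theta-e\,dS].
\end{equation}

\section{Estimates for the Jacobians}\label{estimates}

We need to check that $|\Phi_k|\le1$ almost everywhere on $W_0\cap\{r<2\pi\}$. The
estimates do not depend on $m$ for the following reason. In (\ref{Phi}) and
(\ref{Phi1}), $\xi$ is perturbed by only two terms of the form $a\lambda$. So the
expansions have a bounded number of terms. Each term is obtained from $[\xi]$ by
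at most three contractions with a vector $a$ and three exterior products with a
$1$-form $\lambda$, and these operations have norms $|a|$ and $|\lambda|$.

\medskip\noindent{\bf The form $\Phi_1$ at points of type A where $\theta<\pi/3$ and
$f>1/2$.} This is where we use (\ref{ode}). Set $\gamma=\ip{cy}{e}=O(\e r)$. Since
$c'x=2\cot\theta\,(ce-|c|^2e)$ and $y\perp e$, the denominator in (\ref{dA}) is
\begin{equation}\label{kappa}
\kappa=1-2\gamma\cot\theta-|cy|^2 .
\end{equation}
Notice that $\gamma\cot\theta=O(\e)$, because $r\le20\theta$. We have
$dS=\tan\theta\,d\theta+T'dr$, with $T'=-f'/f=O(r)$. By (\ref{dr}) and (\ref{Xi0}),
\[
\xi+v\,d\theta-e\,dS=\xi+a\,d\theta-T'e\,\big(\ip{n}{\eta}-r\ip{ce}{\xi}\big),
\]
where $a=-e\tan\theta+cy+O(\e r^2/\theta)$. When we expand (\ref{Phi1}), the term
that involves both perturbations has norm $O(r\,|e\wedge a|)=O(\e r^2)$. So, by
(\ref{dA}),
\begin{equation}\label{three}
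\frac{\Phi_1}{F_1}=\Big(1+\frac{\ip{cy}{a}}\kappa\Big)[\xi]
+\ip{e}{\eta}\wedge\Big[\xi;\frac a\kappa\Big]-T'\ip{n}{\eta}\wedge[\xi;e]+O(\e r^2).
\end{equation}
The three main terms are bounded, and they are orthogonal because $n\perp e$. By
(\ref{kappa}),
\[
\frac{\ip{cy}{a}}\kappa=-\gamma\tan\theta+O(\e r^2),\qquad
\frac a\kappa=-e\tan\theta-2\gamma e+cy+O(\e r^2/\theta).
\]
The squared norms of the first two terms in (\ref{three}) are therefore
\[
1-2\gamma\tan\theta+O(\e r^2)\quad\hbox{and}\quad
\tan^2\theta+2\gamma\tan\theta+O(\e r^2).
\]
The terms that are linear in $y$ cancel. Since $F_1=f\cos\theta$, we get from
(\ref{f}) that
\[
|\Phi_1|^2=f^2+f'^2\cos^2\theta+O(\e r^2)\le1-r^2/50+C\e r^2\le1 .
\]

\medskip\noindent{\bf The remaining cases of type A.} Almost everywhere on
$\{g_2=0\}$ we have $\Phi_2=0$ and $\Phi_3=\Phi_1$. So we are left with the points
where $f\le1/2$ or $g_2>0$. At these points $\theta\ge1/5$, either because
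$20\theta\ge r\ge4\pi/3$ or by (\ref{g2}). Then (\ref{cbounds}), (\ref{dr}) and
(\ref{dA}) give
\[
(b-c)x=O(\e s),\qquad d\theta=\ip{e}{\eta}+O(\e r),\qquad dr=\ip{n}{\eta}+O(\e r).
\]
Moreover $dS$ is a combination of $d\theta$ and $dr$ with bounded coefficients. For
$F=F_k$, formula (\ref{Phi}) becomes
\begin{equation}\label{crude}
\Phi_k=F[\xi]+\big(F_\theta\ip{e}{\eta}+F_r\ip{n}{\eta}\big)\wedge[\xi;e]+O(\e(r+s)).
\end{equation}
We can be more precise about the coefficient of $[\xi]$, which is found by setting
$\eta=0$ in (\ref{Phi}). Then $d\theta$, $dr$ and $dS$ are $O(\e r)$, so this
coefficient is $F+O(\e r(r+s+|F_\theta|+|F_r|))$. Altogether,
\begin{equation}\label{general}
|\Phi_k|^2\le N(F)+C\e(r+s)(r+s+|F_\theta|+|F_r|).
\end{equation}

First suppose that $\theta<\pi/3$. For $k=1$ and $f\le1/2$, we have
$N(F_1)\le1-r^2/50$ with $r\ge4\pi/3$, and the error in (\ref{general}) is $O(\e)$.
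Where $g_2>0$, the error is $O(\e(r+s))$ for $k=2$. For $k=3$ it is
$O(\e(r+s)^2)$, because the derivatives of $F_3$ are $O(r+s)$. In both cases
Lemma \ref{Lmodel} gives $|\Phi_k|\le1$.

If $\theta>\pi/3$, then $s=0$ and $F_3=f$. So $|\Phi_3|^2\le1-r^2/50+C\e r^2\le1$, and
$\Phi_1=\Phi_2=\Phi_3/2$.

\medskip\noindent{\bf Points of type B.} Here $r=20\theta$, so $\theta<\pi/10$, and
$g_2=0$ by (\ref{g2}). We only need to consider $\Phi_1$. Now $S$ and
$F=F_1=\cos\theta\cos5\theta$ are functions of $\theta$ alone, and (\ref{Phi}) reduces to
\[
\Phi_1=F[\xi]+d\theta\wedge[\xi;a],\qquad a=F'e+Fv+(F'+FS')(b-c)x .
\]
The last term of $a$ vanishes when $f>1/2$. Otherwise $\theta\ge1/5$, and it is
$O(\e)$. Thus $a=F'e+O(\e\theta)$. Since $|F'|\le6\sin5\theta$, (\ref{dB}) gives
\[
|\Phi_1|^2\le\big(F+O(\e\theta^2)\big)^2+\frac{|a|^2}{18^2}
\le\cos^25\theta+\frac19\sin^25\theta+C\e\theta^2\le1 .
\]
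So we have a slicing, and Lemma \ref{crit} proves Theorem \ref{main} when
$\sigma\le30$.

\medskip\noindent{\bf The case when $\sigma>30$.} Here the two planes can be treated
separately. Take $b=\alpha/\sigma$, so that $b_j\le\e_0$. For $z=x+iy$ with $x\neq0$, set
\[
r=|y|/|bx|,\qquad w_1=f(r)V(x),\qquad G=G_0(x)\hbox{ on }\{w_1>0\},
\]
and set $w_1=0$ when $x=0$. At a point where $e=bx$ is a unit vector, (\ref{pull})
and (\ref{f}) give
\[
|\Phi_1|^2=\big(f-rf'\ip{be}{e}\big)^2+f'^2\le1-r^2/50+C\e_0r^2\le1 .
\]
Set $w_2(z)=w_1(z^*)$, and $G(z)=G(z^*)$ on $\{w_2>0\}$. This defines a slicing,
provided that $w_1w_2=0$. Suppose that $r(z)<2\pi$, and write $z^*=x^*+iy^*$. Then
$x^*=(\cos\alpha)x+(\sin\alpha)y$ and $y^*=(\sin\alpha)x-(\cos\alpha)y$. Hence
\[
|bx^*|\le2|bx|\quad\hbox{and}\quad|y^*|\ge(2\sigma/\pi-2\pi)|bx|>4\pi|bx|,
\]
so $w_2(z)=0$. This completes the proof of Theorem \ref{main}.

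\section{The case of unoriented area}\label{modtwo}

We now prove Theorem \ref{Tmod}. If $\sigma<\pi$, Lawlor \cite{La1} showed that for a
suitable choice of orientations the sum of the two planes is not mass minimizing
among integral currents. Then it is not minimizing modulo $2$ either.

Suppose that $\sigma\ge\pi$. We claim that there is a slicing such that $w_1w_2=0$.
The slicing of Section \ref{equal} has this property, and so does the one we used
for $\sigma>30$. If $\pi\le\sigma\le30$, we repeat Section \ref{curve} with $\pi/2$ in
place of $\pi/3$, and $\pi/4$ in place of $\pi/6$. For $\theta<\pi/2$ we set
\[
s=\frac\pi2-\theta,\qquad g_1=\cos\theta,\qquad g_2=0,\qquad
M=Tc+\int_0^\theta c(t)\tan t\,dt,
\]
and use (\ref{Gw}). For $\theta\ge\pi/2$ we set $w_1=w_2=0$. The function $w_1$ is
still continuous, because $F_1e^S\le1$ and $\rho$ tends to $0$ as $\theta$ tends to
$\pi/2$. We extend to $W^*$ by reflection as before.

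The estimate at points of type B does not change. At points of type A the only new
feature is that $\tan\theta$ is unbounded. When $f>1/2$, the errors in the squared
norms after (\ref{three}) become $O(\e r^2(1+\tan^2\theta))$. They are multiplied by
$F_1^2\le\cos^2\theta$, so the conclusion is the same. When $f\le1/2$, we have
$(b-c)x=O(\e s)$ and $dS=O(1/s)$. So (\ref{crude}) holds with an error $O(\e)$, which
is all we used there. This proves the claim.

Set $\Psi_i=e^{(\log w_i)b}G$ on $\{w_i>0\}$ and $\Psi_i=0$ elsewhere. By
(\ref{polar}), the $m$-dimensional Jacobian of $\Psi_i$ is at most $1$ almost
everywhere. Moreover $\Psi_i$ is an isometry on $P_i$ and vanishes on the other plane.
Let $D_i=P_i\cap\{w_i\le R\}$, and let $Q$ be a compactly supported rectifiable chain
modulo $2$ with $\partial Q=\partial D_1+\partial D_2$. Given $\delta>0$, translate $Q$
by a small generic vector as in Lemma \ref{crit}. Compose $\Psi_i$ with a Lipschitz map
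of $\R^m$ that sends a neighborhood of $0$ to $0$, preserves $\{V\le\delta\}$, and is the
identity outside this set. The result is locally Lipschitz on $\C^m$, and by the
constancy theorem the image of $Q$ under it covers $\{\delta<V<R-\delta\}$. So the mass
of $Q$ in $\{w_i>0\}$ is at least $(R-2\delta)\mu(\Sp^{m-1})$. These two sets are
disjoint, and Theorem \ref{Tmod} follows.

\section{Two planes in $\R^4$}\label{four}

We prove Theorem \ref{Tfour} by counting points in the fibers of four linear
projections. Set $P(t)=e^{it\alpha}\R^2$, so that $P_1=P(0)$ and $P_2=P(1)$. We identify
$P(t)$ with its unit $2$-vector. Let $L_t$ be the orthogonal projection onto
$P(t)^\perp$. Its Jacobian on a plane $\tau$ is $j_t(\tau)=|\tau\wedge P(t)|$. Set
\[
A=\alpha_1+\alpha_2,\qquad A'=\pi-A,\qquad B=\alpha_2-\alpha_1,\qquad
h=\sin\alpha_1\sin\alpha_2 .
\]
Then $A',B\in[0,\pi/5]$, $2h=\cos A'+\cos B$, and $j_t(P(t\pm1))=h$.

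\begin{lemma}\label{Lfour}
Each of the functions $j_{-1}+j_0+j_1$, $j_0+j_1+j_2$ and $j_{-1}+j_2$ is at most $2h$.
\end{lemma}

\begin{proof}
Let $e_1,e_2$ be the standard basis of $\R^2$, and $f_k=ie_k$. Then
\begin{align*}
2P(t)={}&\cos(tA)(e_1\wedge e_2-f_1\wedge f_2)+\sin(tA)(e_1\wedge f_2+f_1\wedge e_2)\\
&+\cos(tB)(e_1\wedge e_2+f_1\wedge f_2)+\sin(tB)(e_1\wedge f_2-f_1\wedge e_2).
\end{align*}
The two lines lie in the two eigenspaces of the Hodge star. The components of a unit
simple $2$-vector $\tau$ in these spaces both have norm $1/\sqrt2$. Hence, for any signs
$\epsilon_k$,
\begin{equation}\label{comass}
\Big|\tau\wedge\sum_k\epsilon_kP(t_k)\Big|\le
\frac12\Big|\sum_k\epsilon_ke^{it_kA}\Big|+\frac12\Big|\sum_k\epsilon_ke^{it_kB}\Big| .
\end{equation}
Suppose that the $t_k$ are three consecutive integers. If the two outer signs agree, the
right-hand side is $\frac12(2\cos A'\mp1)+\frac12(2\cos B\pm1)=2h$. If they differ, it is
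\[
\tfrac12(1+4\sin^2A')^{1/2}+\tfrac12(1+4\sin^2B)^{1/2}\le\cos A'+\cos B,
\]
because $\cos^2(\pi/5)>5/8$. If the $t_k$ are $-1$ and $2$, the right-hand side of
(\ref{comass}) is $\sin\frac{3A'}2+\cos\frac{3B}2$ or $\cos\frac{3A'}2+\sin\frac{3B}2$.
Both are at most $2h$, since $\sin\frac{3u}2$ and $\cos\frac{3u}2$ are at most $\cos u$
for $0\le u\le\pi/5$.
\end{proof}

Let $\psi$ be a Lipschitz map that is the identity outside the unit ball, and let $D_i$
be the unit disk of $P_i$. Let $E_i$ be the set of points that have a finite odd number of
preimages under $\psi$ in $D_i$. This is a rectifiable subset of $\psi(D_i)$. For almost
every $u\in P(t)^\perp$, the number of points of $E_i\cap L_t^{-1}(u)$ has the parity of
the degree of $L_t\circ\psi$ on $D_i$ at $u$. So it is odd exactly when $u\in L_t(D_i)$.
By the area formula,
\[
\int_{E_1}j_{-1}\,d\HH^2\ge\pi h\quad\hbox{and}\quad\int_{E_2}j_2\,d\HH^2\ge\pi h,
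\]
where the $j_t$ are evaluated on the approximate tangent plane.

Now $L_0(D_1)$ is a single point. So almost every fiber of $L_0$ over $L_0(D_2)$ meets
$E_1$ an even number of times and $E_2$ an odd number of times. Such a fiber meets the
symmetric difference $E_1\triangle E_2$. The same argument applies to $L_1$, and we get that
\[
\int_{E_1\triangle E_2}(j_0+j_1)\,d\HH^2\ge2\pi h .
\]
Add the three inequalities. On $E_1\setminus E_2$, $E_2\setminus E_1$ and $E_1\cap E_2$, the
integrands are the three functions of Lemma \ref{Lfour}. Hence
$2h\,\HH^2(E_1\cup E_2)\ge4\pi h$, and $\HH^2(\psi(D_1\cup D_2))\ge2\pi$. Since $X$ is a cone,
this proves Theorem \ref{Tfour}.

\end{document}
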